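\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\epsilon}
\newcommand{\area}{\mathcal A}
\newcommand{\rilarea}{\overline{\mathcal A}}
\newcommand{\rilrilarea}{\overline{\overline{\mathcal A}}}
\newcommand{\Leb}{\mathcal L^n}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Liploc}{{\rm Lip}_{\rm loc}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\spt}{{\rm spt}}
\newcommand{\defect}{{\rm def}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Exc}{\mathbf E}
\newcommand{\hM}{\widehat M}

\title{Partial regularity for minimizers of the relaxed area of graphs in arbitrary dimension and codimension}
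\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Om\subset\R^n$ be a bounded open set. We prove that every local minimizer $u:\Om\to\R^N$ of the $L^1$-relaxed area functional, and every limit of an area minimizing sequence of Lipschitz graphs with fixed boundary values, is a real analytic solution of the minimal surface system outside a relatively closed set of measure zero. There is no restriction on $n$, on $N$, or on the size of the data. The main tool is a gluing estimate within the class of graphs. The same estimate identifies, for every map of finite relaxed area, the absolutely continuous part of De Giorgi's countably subadditive envelope.
\end{abstract}

\noindent{\bf AMS (MOS) 2020 Subject Classification:} 49Q05, 49N60, 49J45, 49Q15, 53A10.

\section{Introduction}

Let $n\geq2$, $N\geq1$, and let $\Om\subset\R^n$ be a bounded open set. For $\xi\in\R^{N\times n}$ let $M(\xi)$ be the vector of all minors of $\xi$, the minor of order zero being $1$. The graph of a locally Lipschitz map $v:\Om\to\R^N$ has area
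$$
\area(v,\Om):=\int_\Om|M(\nabla v)|\,dx=\int_\Om\sqrt{\det(I+\nabla v^T\nabla v)}\,dx .
$$
Given a Lipschitz map $\psi:\R^n\to\R^N$, the Cartesian Plateau problem is
\begin{equation}\label{eq:plateau}
\inf\big\{\area(v,\Om): v\in{\rm Lip}(\overline\Om;\R^N),\ v=\psi\text{ on }\partial\Om\big\},
\end{equation}
and its Euler--Lagrange equation is the minimal surface system
\begin{equation}\label{eq:MSS}
\sum_{i,j=1}^n\partial_i\big(\sqrt{\det\gamma}\,\gamma^{ij}\partial_ju\big)=0,
\qquad \gamma:=I+\nabla u^T\nabla u,\quad(\gamma^{ij}):=\gamma^{-1}.
\end{equation}
A bound on the area gives compactness in $L^1$, so the direct method leads to the relaxed area
\begin{equation}\label{eq:relaxed}
\rilarea(u,\Om):=\inf\Big\{\liminf_{k\to\infty}\area(u_k,\Om): u_k\in C^1(\Om;\R^N),\ u_k\to u\text{ in }L^1(\Om;\R^N)\Big\}.
\end{equation}
A sequence $u_k\to u$ as in \eqref{eq:relaxed} with $\area(u_k,\Om)\to\rilarea(u,\Om)<\infty$ is called a \emph{recovery sequence}. We call $u$ a \emph{local minimizer} of $\rilarea(\cdot,\Om)$ if $\rilarea(u,\Om)<\infty$ and $\rilarea(u,\Om)\le\rilarea(v,\Om)$ whenever $v\in L^1(\Om;\R^N)$ and $u-v$ has compact support in $\Om$.

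For $N=1$ the relaxed area has an integral representation, and its local minimizers are analytic in $\Om$ \cite{Giu}. For $N\ge2$, Acerbi and Dal Maso \cite{ADM} confirmed a conjecture of De Giorgi \cite{DG} by showing that $\rilarea(u,\cdot)$ need not be subadditive. Its value is hard to compute even for very symmetric maps \cite{BES,S}. Bellettini, Scala and Scianna \cite{BSS} bounded it from above for circle valued Sobolev maps on planar domains, and determined its countably subadditive envelope for those maps.

Here we ask whether the generalized solutions produced by relaxation are minimal graphs. Full regularity is false. Lawson and Osserman \cite{LO} found smooth data on the ball of $\R^4$ which bound no Lipschitz minimal graph. Mooney and Savin \cite{MS} showed that, already for $n=3$ and $N=2$, the limit of a minimizing sequence for \eqref{eq:plateau} can jump across an interior surface, over which the limit of the graphs has a vertical part that is not minimal. In particular the limit is not stationary and the usual monotonicity formula is unavailable. They ask what can be said about such limits in general \cite[Question 1.1]{MS}, and observe that almost nothing is known. Our main result (Section \ref{sec:main}) is the following.

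\begin{theorem}\label{teo:main}
Let $u_k\to u$ in $L^1(\Om;\R^N)$, and assume one of the following:
\begin{itemize}
\item[{\rm(D)}] $(u_k)$ is a minimizing sequence for \eqref{eq:plateau};
\item[{\rm(R)}] $u$ is a local minimizer of $\rilarea(\cdot,\Om)$ and $(u_k)$ is a recovery sequence for $u$.
\end{itemize}
Then there is a relatively closed set $\Sigma\subset\Om$ of Lebesgue measure zero such that $u$ is real analytic and solves \eqref{eq:MSS} in $\Om\setminus\Sigma$. Moreover, along a subsequence,
\begin{equation}\label{eq:strong}
M(\nabla u_k)\to M(\nabla u)\qquad\text{in }L^1_{\rm loc}(\Om\setminus\Sigma).
\end{equation}
\end{theorem}

Every minimizing sequence for \eqref{eq:plateau} has a subsequence converging in $L^1$, so the theorem applies to all domains and all Lipschitz data. By \eqref{eq:strong}, over $\Om\setminus\Sigma$ the graphs converge to the graph of $u$ both as currents and as varifolds. Thus vertical parts and cancellations in $\Om\times\R^N$ occur only over a closed null set. The example in \cite{MS} shows that $\Sigma$ can have positive $\Ha^{n-1}$ measure. We also prove (Theorem \ref{teo:porous}) that each ball contains a regular ball whose relative size depends only on $n$, $N$ and the area ratio. Consequently the singular points with area density below a given bound form a set of Hausdorff dimension less than $n$.

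Our second result concerns arbitrary maps of finite relaxed area. Such a map $u$ belongs to $BV(\Om;\R^N)$. We write $Du=\nabla u\,\Leb+D^su$ and define $\area(u,\cdot)$ by means of $\nabla u$. De Giorgi's envelope is the set function
$$
\rilrilarea(u,Z):=\inf\Big\{\sum_{k=1}^\infty\rilarea(u,U_k): U_k\subseteq\Om\text{ open},\ Z\subseteq\bigcup_{k=1}^\infty U_k\Big\},\qquad Z\subseteq\Om .
$$

\begin{theorem}\label{teo:envelope}
Let $u\in L^1(\Om;\R^N)$ satisfy $\rilarea(u,\Om)<\infty$.
\begin{itemize}
\item[{\rm(i)}] For every recovery sequence, $\nabla u_k\to\nabla u$ in measure.
\item[{\rm(ii)}] There is a finite measure $\sigma_u\ge|D^su|$, singular with respect to $\Leb$, such that
$$
\rilrilarea(u,Z)=\int_Z|M(\nabla u)|\,dx+\sigma_u(Z)\qquad\text{for all Borel sets }Z\subseteq\Om .
$$
\item[{\rm(iii)}] $\rilarea(u,\Om)=\area(u,\Om)$ if and only if $u$ is the $L^1$ limit of $C^1$ maps with equi-integrable minors. In this case $M(\nabla u_k)\to M(\nabla u)$ in $L^1(\Om)$ for every recovery sequence.
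\end{itemize}
\end{theorem}

For $n=2$ and $u\in W^{1,1}(\Om;\mathbb S^1)$, statement (ii) is proved in \cite{BSS}, with the further information that $\sigma_u=0$. The lower bound in (ii) is due to \cite{ADM}. Statement (iii) is an endpoint version of a theorem of Mal\'y \cite{Ma}, who passes from weak approximation of the minors in $L^p$ to strong approximation in $L^q$ for $q<p$. Mucci \cite{Mu} characterized approximability in area in a different way, through two-dimensional sections.

Let us compare Theorem \ref{teo:main} with earlier regularity results. The area integrand is only linearly coercive in $\nabla u$, while it grows with the power $q=\min\{n,N\}$. The partial regularity theory for linearly coercive functionals covers convex integrands of linear growth \cite{AG} and relaxed quasiconvex functionals with $q<\frac n{n-1}$ \cite{GK}, and this excludes the area whenever $N\geq2$. The polyconvex theory of \cite{FH} needs superlinear coercivity, and the results of \cite{Di} on \eqref{eq:MSS} concern Lipschitz solutions. Partial regularity has also been studied for minimizing currents \cite{Alm} and for Cartesian currents minimizing certain variational integrals \cite{GMS89}. However, minimizing among currents is a different problem from \eqref{eq:plateau}. For instance, let $\Om$ be the unit disc and let $\psi|_{\partial\Om}$ describe the commutator of two externally tangent circles of radius $R$ in $\R^2$ (the double eight, see \cite{GMS,MuS}). Every continuous extension covers one of the two discs, so the infimum \eqref{eq:plateau} is at least $\pi R^2$. The graph of the $0$-homogeneous extension, on the other hand, is a Cartesian current of mass $O(R)$ as $R\to\infty$.

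The difficulty is therefore to build competitors which are graphs, although the failure of subadditivity says that two graphs cannot always be joined cheaply. Proposition \ref{prop:gluing} shows that they can be joined across a layer of width $\delta$, at a cost \emph{linear} in their excess, provided the excess in each ball of radius $\delta$ is $O(\delta^n)$. We use this estimate twice: to show that the excess of the limit vanishes at almost every point, and to show that small excess decays. Since no formula for $\rilarea$ is available, we work throughout with the limit measures of the approximating sequence.

Several ingredients come from earlier work. Gluing cell by cell on a well chosen grid goes back to Luckhaus \cite{Lu}. Filling the singularity of a homogeneous map with a rescaled map of small volume is familiar from the approximation of graphs \cite{ADM,Mu}. The isoperimetric inequality for maps follows from \cite{FF,Wh}. The blow-up scheme is the classical one, as in \cite{Ev,Lu}, and the use of porosity follows Kristensen and Mingione \cite{KM}.

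The paper is organized as follows. Section \ref{sec:notation} introduces the excess integrands and the limits of minimizing sequences. Section \ref{sec:gluing} contains the gluing estimate, which is applied at points of finite density in Section \ref{sec:density} and at points of small excess in Section \ref{sec:decay}. Theorems \ref{teo:main} and \ref{teo:envelope} are proved in Sections \ref{sec:main} and \ref{sec:envelope}. The Appendix contains a proof of the isoperimetric inequality.

We do not prove that $\Sigma$ has dimension at most $n-1$, as is hoped in \cite{MS}. The regularity of the vertical parts and the behaviour at $\partial\Om$ also remain open.

\section{Notation and preliminaries}\label{sec:notation}

Balls $B_r(x)$ are open, $B_r:=B_r(0)$, and $|Z|:=\Leb(Z)$. Constants $C$ may change from line to line and depend only on $n$ and $N$, unless otherwise stated. Weak convergence of Radon measures on $\Om$ is in duality with $C_c(\Om)$. For $BV$ functions we refer to \cite{AFP}.

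Mollification with a locally finite partition of unity approximates any $v\in\Liploc(\Om;\R^N)$ by smooth maps $v'$ for which $v'-v$ and $M(\nabla v')-M(\nabla v)$ are arbitrarily small in $L^1(\Om)$. Hence $C^1$ can be replaced by $\Liploc$ in \eqref{eq:relaxed}. Minors are null Lagrangians: if $z,w\in\Liploc(\Om;\R^N)$ agree outside an open set $U\Subset\Om$, then
\begin{equation}\label{eq:null}
\int_UM(\nabla z)\,dx=\int_UM(\nabla w)\,dx .
\end{equation}

\subsection{The integrands $G$ and $E_A$}

The function
$$
\Phi(t):=\sqrt{1+t^2}-1=\frac{t^2}{1+\sqrt{1+t^2}},\qquad t\ge0,
$$
is convex and increasing, and satisfies
\begin{equation}\label{eq:Phi}
\begin{gathered}
\tfrac13\min\{t,t^2\}\le\Phi(t)\le\min\{t,\tfrac12t^2\},\\
\Phi(st)\le\max\{s,s^2\}\Phi(t),\qquad\Phi(s+t)\le2\Phi(s)+2\Phi(t).
\end{gathered}
\end{equation}
Let $\xi$ be a linear map from a Euclidean space of dimension at most $n$ to $\R^N$, and let $M_i(\xi)$ be the vector of its minors of order $i$. The Euclidean norm $|M_i(\xi)|$ does not depend on the choice of orthonormal bases. We set
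$$
G(\xi):=\Phi(|\xi|)+\sum_{i\ge2}|M_i(\xi)|.
$$
If $P$ is linear, with operator norm $\|P\|$, then
\begin{equation}\label{eq:chain}
|M_i(\xi P)|\le\|P\|^i|M_i(\xi)|,\qquad G(\xi P)\le\max\{1,\|P\|\}^n\,G(\xi).
\end{equation}
Moreover
\begin{equation}\label{eq:G}
|M(\xi)|-1\le G(\xi)\le C\big(|M(\xi)|-1\big),\qquad \tfrac13|\xi|^2\le G(\xi)\le C|\xi|^2\ \text{ if }|\xi|\le1 .
\end{equation}
For the upper bounds, note that for $i\geq2$ we have $|M_i(\xi)|\le|\xi|^2\le3\Phi(|\xi|)$ if $|\xi|\le1$, and $|M_i(\xi)|\le|M(\xi)|\le4(|M(\xi)|-1)$ if $|\xi|>1$.

Put $\hM:=M/|M|$. For $A,\xi\in\R^{N\times n}$ we define the \emph{excess integrand}
\begin{equation}\label{eq:E}
E_A(\xi):=|M(\xi)|-\hM(A)\cdot M(\xi)=\tfrac12|M(\xi)|\,\big|\hM(\xi)-\hM(A)\big|^2 .
\end{equation}
Up to fixed signs, $M(\xi)$ lists the components of $(e_1,\xi e_1)\wedge\dots\wedge(e_n,\xi e_n)$. The shear $(x,y)\mapsto(x,y+Ax)$ therefore induces a linear map $T_A$, polynomial in $A$, with
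\begin{equation}\label{eq:shear}
M(A+\zeta)=T_AM(\zeta),\qquad T_A^{-1}=T_{-A}.
\end{equation}

\begin{lemma}[\textbf{Properties of $E_A$}]\label{lem:E}
Let $|A|,|A'|\le L$. With $C=C(n,N,L)$, for all $\xi\in\R^{N\times n}$ we have:
\begin{itemize}
\item[{\rm(a)}] $C^{-1}G(\xi-A)\le E_A(\xi)\le C\,G(\xi-A)$;
\item[{\rm(b)}] $|M(\xi)-M(A)|\le C\big(t+t^{-1}E_A(\xi)\big)$ for all $t\in(0,1]$;
\item[{\rm(c)}] $E_{A'}(\xi)\le C\big(E_A(\xi)+|A-A'|^2\big)$;
\item[{\rm(d)}] there is a quadratic form $q_A$, continuous in $A$, with $C^{-1}|\zeta|^2\le q_A(\zeta)\le C|\zeta|^2$, such that $|E_A(A+\zeta)-q_A(\zeta)|\le C|\zeta|^3$ for $|\zeta|\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta:=\xi-A$. The map $p\mapsto T_Ap/|T_Ap|$ is bi-Lipschitz on the unit sphere, with constant $C$, and it sends $\hM(\zeta)$ to $\hM(\xi)$ and $\hM(0)$ to $\hM(A)$. By \eqref{eq:E} and \eqref{eq:shear}, $E_A(\xi)$ is thus comparable to $E_0(\zeta)=|M(\zeta)|-1$. Now (a) follows from \eqref{eq:G}, and (b) follows from
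$$
|M(\xi)-M(A)|\le C|M(\zeta)-M(0)|=C\big(E_0(\zeta)^2+2E_0(\zeta)\big)^{1/2}.
$$
By \eqref{eq:E} we have $E_{A'}(\xi)\le2E_A(\xi)+C|A-A'|^2|M(\xi)|$, and $|M(\xi)|\le C(1+E_A(\xi))$ by (b). This gives (c). Finally, $E_A(A+\zeta)$ is a smooth nonnegative function of $(A,\zeta)$ which vanishes at $\zeta=0$. So (d) follows from Taylor's formula, (a) and \eqref{eq:G}.
\end{proof}

\subsection{Minimizing sequences and their limits}

\begin{Definition}[\textbf{Limit triple}]
A sequence $(u_k)\subset\Liploc(\Om;\R^N)$ converges to the triple $(u,\nu,m)$ if
$$
u_k\to u\ \text{ in }L^1_{\rm loc}(\Om;\R^N),\qquad|M(\nabla u_k)|\,\Leb\rightharpoonup\nu,\qquad M(\nabla u_k)\,\Leb\rightharpoonup m .
$$
\end{Definition}

Then $|m|\le\nu$, and the components of order one of $m$ are those of $Du$. In particular $u\in BV_{\rm loc}$ and $|Du|\le\nu$. A sequence which converges in $L^1_{\rm loc}$ and has locally bounded areas has a subsequence converging to a triple.

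For $w\in\Liploc(\Om;\R^N)$ and $U\Subset\Om$ open, let
$$
\defect(w,U):=\sup\big\{\area(w,U)-\area(z,U): z\in\Liploc(\Om;\R^N),\ \spt(z-w)\subset U\big\}.
$$
This quantity is nonnegative and increases with $U$.

\begin{Definition}[\textbf{Minimal triple}]
A sequence $(u_k)\subset\Liploc(\Om;\R^N)$ is locally minimizing if $\defect(u_k,U)\to0$ for every open $U\Subset\Om$. A triple is minimal if it is the limit of a locally minimizing sequence.
\end{Definition}

These notions are preserved by restriction to open subsets, by the addition of constants, and by the rescalings $u_k\mapsto r^{-1}u_k(x+r\,\cdot)$.

\section{A gluing estimate for Lipschitz graphs}\label{sec:gluing}

On a cube of dimension $j\le n$, or on its boundary, $\nabla$ denotes the tangential gradient, and integrals are taken with respect to the Hausdorff measure of the appropriate dimension. The point of the next lemma is that the estimate does not involve the oscillation of the boundary datum, which for $j\ge3$ is not controlled by the area.

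\begin{lemma}[\textbf{Filling a cell}]\label{lem:cell}
Let $\sigma$ be a unit cube of dimension $j\in\{2,\dots,n\}$, let $f:\partial\sigma\to\R^N$ be Lipschitz, and put $e:=\int_{\partial\sigma}G(\nabla f)$. Then $f$ has a Lipschitz extension $\bar f:\sigma\to\R^N$ with
$$
\int_\sigma G(\nabla\bar f)\le C(e+e^2).
$$
\end{lemma}

\begin{proof}
If $e=0$ then $f$ is constant, so let $e>0$. By \eqref{eq:chain} we may replace $\sigma$ by $[-1,1]^j$. Write $t=t(x):=\max_i|x_i|$ and $\hat x:=x/t$.

Suppose $j=2$. Let $\ell$ be the length of $f$, let $c$ be one of its values, and set $\bar f(x):=c+t\,(f(\hat x)-c)$. Since $|f-c|\le\ell$,
$$
|\nabla\bar f(x)|\le C\big(\ell+|\nabla f(\hat x)|\big),\qquad|M_2(\nabla\bar f(x))|\le C\ell\,|\nabla f(\hat x)| .
$$
Hence $\int_\sigma G(\nabla\bar f)\le C(\Phi(\ell)+e+\ell^2)$. Jensen's inequality gives $\Phi(\ell)\le Ce$, and $\ell^2=\Phi(\ell)^2+2\Phi(\ell)$. This proves the claim for $j=2$.

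Suppose $j\ge3$. Then $|M_{j-1}(\nabla f)|\le G(\nabla f)$, so Lemma \ref{lem:iso} gives a Lipschitz extension $W$ of $f$ with $\int_\sigma|M_j(\nabla W)|\le Ce^{j/(j-1)}\le C(e+e^2)$. For $\eps\in(0,1)$ set
$$
\bar f(x):=\begin{cases}f(\hat x)&\text{if }t\ge\eps,\\ W(x/\eps)&\text{if }t\le\eps.\end{cases}
$$
On $\{t>\eps\}$ the minors of order $j$ vanish. There, by \eqref{eq:Phi} and \eqref{eq:chain},
$$
\Phi(|\nabla\bar f(x)|)\le Ct^{-2}\Phi(|\nabla f(\hat x)|),\qquad|M_i(\nabla\bar f(x))|\le Ct^{-i}|M_i(\nabla f(\hat x))|\quad(2\le i\le j-1).
$$
As $j-1\ge2$, we get $G(\nabla\bar f(x))\le Ct^{1-j}G(\nabla f(\hat x))$, and so $\int_{\{t>\eps\}}G(\nabla\bar f)\le Ce$. On the remaining cube,
$$
\int_{\{t<\eps\}}G(\nabla\bar f)\le\sum_{i=1}^j\eps^{j-i}\int_\sigma|M_i(\nabla W)| .
$$
For $\eps$ small the terms with $i<j$ add up to at most $e$, and the proof is complete.
\end{proof}

The estimate of Lemma \ref{lem:cell} is superlinear. We therefore need a grid which is good on every face, and not only on average. We obtain it from the local lemma of Erd\H os and Lov\'asz \cite{EL}: \emph{consider finitely many events, each of probability at most $1/(4D)$, where $D\geq 1$. If each of them is independent of the $\sigma$-algebra generated by all but at most $D$ of the others, then with positive probability none of them occurs.}

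\begin{Proposition}[\textbf{Gluing}]\label{prop:gluing}
Let $K\subset\Om$ be compact and nonempty, let $d:=\dist(\cdot,K)$, and let $\delta>0$ satisfy $\{d\le2\delta\}\subset\Om$. Given $v,w\in\Liploc(\Om;\R^N)$, set
$$
S:=\{\delta<d<2\delta\},\qquad g:=G(\nabla v)+G(\nabla w)+\Phi\Big(\frac{|v-w|}\delta\Big).
$$
Suppose that, for some $\Lambda>0$,
\begin{equation}\label{eq:hyp}
\int_{S\cap B_\delta(x)}g\,dy\le\Lambda\delta^n\qquad\forall x\in S .
\end{equation}
Then there is $z\in\Liploc(\Om;\R^N)$ with $z=v$ on $\{d\le\delta\}$, $z=w$ on $\Om\cap\{d\ge2\delta\}$, and
\begin{equation}\label{eq:gluing}
\int_SG(\nabla z)\,dx\le C(n,N,\Lambda)\int_Sg\,dx .
\end{equation}
\end{Proposition}

\begin{proof}
The statement is invariant under dilations of $\R^n\times\R^N$, so we assume $\delta=10\sqrt n$. Only the values on $\{d\le2\delta\}$ matter, so we may also assume that $v$ and $w$ are Lipschitz on $\R^n$. We regard $g$ as a Borel function, equal to $+\infty$ where $v$ or $w$ is not differentiable.

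Consider the closed unit cubes with vertices in $\mathbb Z^n$, and let $\mathcal Q$ be the finite family of those meeting $\{d=\frac32\delta\}$. Every other cube lies in $\{d<\frac32\delta\}$ or in $\{d>\frac32\delta\}$. Let $P_{\rm in}$ and $P_{\rm out}$ be the unions of the cubes of these two kinds; they are closed and disjoint. Let $\mathcal F$ be the family of all faces, of dimension $0,\dots,n$, of the cubes in $\mathcal Q$, and let $\mathcal V$ be the set of their vertices. For $\sigma\in\mathcal F$ put
$$
\sigma^*:=\{x:\dist(x,\sigma)<1\}\subset S,\qquad b_\sigma:=\int_{\sigma^*}g\,dx .
$$
By \eqref{eq:hyp},
\begin{equation}\label{eq:b}
b_{\sigma'}\le b_\sigma\le C\Lambda\qquad\text{whenever }\sigma'\subseteq\sigma .
\end{equation}

\textit{Step 1: choice of the grid.} For $a\in\mathcal V$ let $\eta_a(x):=\prod_{i=1}^n(1-|x_i-a_i|)^+$, and define
$$
\Psi(x):=x+\sum_{a\in\mathcal V}\eta_a(x)\,\zeta_a,
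$$
where the $\zeta_a$ are independent and uniformly distributed in $B_{r_0}$. We fix $r_0=r_0(n)<1$ so small that $\Psi-{\rm id}$ is always $\frac12$-Lipschitz. Then $\Psi$ is a homeomorphism of $\R^n$, and $\Psi$ and $\Psi^{-1}$ are $2$-Lipschitz. It is the identity outside the compact subset $\{|d-\frac32\delta|\le2\sqrt n\}$ of $S$, so $\Psi(S)=S$.

Let $\sigma\in\mathcal F$ have dimension $j$, and let $x\in\sigma$. Then $\eta_a(x)=0$ unless $a$ is a vertex of $\sigma$, and $\eta_a(x)\ge2^{-n}$ for at least one $a$. Conditioning on all the variables except this $\zeta_a$, we see that the law of $\Psi(x)$ has a density bounded by $C$. It is concentrated on $\sigma^*$. By Fubini's theorem, the random variable
$$
X_\sigma:=\int_\sigma g\circ\Psi\,d\Ha^j
$$
has expectation at most $C_0b_\sigma$, with $C_0=C_0(n)$. It depends only on the $\zeta_a$ with $a\in\sigma$, so it is independent of the family $\{X_{\sigma'}:\sigma'\cap\sigma=\emptyset\}$. At most $D=D(n)$ faces meet $\sigma$. By Markov's inequality, the event $\{X_\sigma>4DC_0b_\sigma\}$ has probability at most $1/(4D)$. By the local lemma we can fix the $\zeta_a$ so that $X_\sigma\le4DC_0b_\sigma$ for all $\sigma\in\mathcal F$.

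Put $\tilde v:=v\circ\Psi$ and $\tilde w:=w\circ\Psi$. Since $X_\sigma<\infty$, the maps $v$ and $w$ are differentiable at $\Psi(x)$ for $\Ha^j$-a.e.\ $x\in\sigma$. The chain rule and \eqref{eq:chain} give, for all $\sigma\in\mathcal F$ of positive dimension and all $a\in\mathcal V$,
\begin{equation}\label{eq:good}
\int_\sigma\big(G(\nabla\tilde v)+G(\nabla\tilde w)\big)\le Cb_\sigma,\qquad\Phi(|\tilde v(a)-\tilde w(a)|)\le Cb_{\{a\}} .
\end{equation}

\textit{Step 2: extension.} Define $\tilde z:=\tilde v$ on $P_{\rm in}$, and $\tilde z:=\tilde w$ on $P_{\rm out}$ and at the remaining vertices. By induction on $j=1,\dots,n$ we extend $\tilde z$, as a Lipschitz map, to the faces $\sigma\in\mathcal F$ of dimension $j$, in such a way that
\begin{equation}\label{eq:induction}
\int_\sigma G(\nabla\tilde z)\le C(n,N,\Lambda)\,b_\sigma .
\end{equation}
If $\sigma$ lies in $P_{\rm in}$ or in $P_{\rm out}$, then $\tilde z$ is already defined on $\sigma$, and \eqref{eq:induction} follows from \eqref{eq:good}. Otherwise the relative interior of $\sigma$ misses both sets, and $\tilde z$ is so far defined only on $\partial\sigma$.

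If $\sigma$ is an edge with endpoints $a,a'$, we extend affinely. Since
$$
|\tilde z(a)-\tilde z(a')|\le|\tilde v(a)-\tilde w(a)|+|\tilde v(a')-\tilde w(a')|+\int_\sigma|\nabla\tilde w|,
$$
estimate \eqref{eq:induction} follows from \eqref{eq:Phi}, Jensen's inequality, \eqref{eq:good} and \eqref{eq:b}. If $j\ge2$, the inductive assumption and \eqref{eq:b} give $e:=\int_{\partial\sigma}G(\nabla\tilde z)\le C(n,N,\Lambda)b_\sigma$. As $b_\sigma\le C\Lambda$, also $e+e^2\le C(n,N,\Lambda)b_\sigma$, and Lemma \ref{lem:cell} provides the extension.

The resulting map $\tilde z$ is Lipschitz on $\R^n$, and $z:=\tilde z\circ\Psi^{-1}$ has the required values outside $S$. Using \eqref{eq:chain}, a change of variables and \eqref{eq:induction} with $j=n$, we find
$$
\int_SG(\nabla z)\le C\int_SG(\nabla\tilde z)\le C\int_S\big(G(\nabla v)+G(\nabla w)\big)+C(n,N,\Lambda)\sum_{Q\in\mathcal Q}b_Q .
$$
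The sets $Q^*\subset S$ have bounded overlap, and \eqref{eq:gluing} follows.
\end{proof}

\section{Limits of graphs at points of finite density}\label{sec:density}

In this section $(u_k)$ converges to a triple $(u,\nu,m)$, not necessarily minimal. For integers $h\ge1$ let
$$
F_h:=\big\{x\in\Om:\dist(x,\partial\Om)\ge1/h,\ \ \nu(B_r(x))\le hr^n\ \ \forall r\in(0,1/h)\big\},\qquad F:=\bigcup_hF_h .
$$
The sets $F_h$ increase with $h$. They are compact, because $x\mapsto\nu(B_r(x))$ is lower semicontinuous. Their union $F$ is the set where $\nu$ has finite upper density, so $|\Om\setminus F|=0$.

Since $|Du|\le\nu$, the Poincar\'e inequality on the balls $B_{2^{-i}r}(x)$ shows that each $x\in F_h$ is a Lebesgue point of $u$, with $\int_{B_r(x)}|u-u(x)|\,dy\le Chr^{n+1}$ for $r<1/h$. Comparing overlapping balls, we see that $u$ is Lipschitz on $F_h$. Let $v$ be a Lipschitz extension of $u|_{F_h}$ to $\R^n$. Then $\nabla v=\nabla u$ a.e.\ on $F_h$, and there is a constant $C'$ with
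\begin{equation}\label{eq:uv}
\int_{B_r(x)}|u-v|\,dy\le C'r^{n+1}\qquad\forall x\in F_h,\ \forall r<1/h .
\end{equation}

\begin{lemma}[\textbf{Replacement on a compact set}]\label{lem:replacement}
Let $K\subseteq F_h$ be compact and nonempty. There are a subsequence $(u_{k_i})$, open sets $U_i\Subset\Om$ decreasing to $K$, and maps $z_i\in\Liploc(\Om;\R^N)$ with $z_i=u_{k_i}$ outside $U_i$, such that $\|z_i-u_{k_i}\|_{L^1(\Om)}\to0$ and
\begin{align}
\area(u_{k_i},U_i)&\to\nu(K),&\int_{U_i}M(\nabla u_{k_i})\,dx&\to m(K),\label{eq:old}\\
\area(z_i,U_i)&\to\area(u,K),&\int_{U_i}M(\nabla z_i)\,dx&\to\int_KM(\nabla u)\,dx.\label{eq:new}
\end{align}
\end{lemma}

\begin{proof}
In this proof constants may depend on $h$, $v$ and $C'$, but not on $\delta$ or $k$. Let $d:=\dist(\cdot,K)$. Choose $\delta_i\downarrow0$ with $5\delta_i<1/h$ and $\nu(\{d=2\delta_i\})=0$, and set $U_i:=\{d<2\delta_i\}$.

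Fix $i$ and write $\delta=\delta_i$. Let $S$ and $g=g_k$ be as in Proposition \ref{prop:gluing}, with $w=u_k$. Let $\{x_1,\dots,x_J\}$ be a maximal $\delta$-separated subset of $S$. Each ball $B_{2\delta}(x_l)$ lies in a ball $B_{4\delta}(y_l)$ with $y_l\in K$. Since $g_k\le C|M(\nabla u_k)|+|u_k-v|/\delta$, the definition of $F_h$ and \eqref{eq:uv} give
$$
\limsup_{k\to\infty}\int_{B_{2\delta}(x_l)}g_k\le C\nu(B_{5\delta}(y_l))+\frac1\delta\int_{B_{4\delta}(y_l)}|u-v|<\Lambda\delta^n,
$$
with $\Lambda$ independent of $i$ and $l$. Every ball $B_\delta(x)$ with $x\in S$ lies in some $B_{2\delta}(x_l)$, so \eqref{eq:hyp} holds for large $k$. The balls $B_{\delta/2}(x_l)$ are disjoint and contained in $\{0<d<3\delta\}$. Therefore, for large $k$,
$$
\int_Sg_k\le J\Lambda\delta^n\le C\,|\{0<d<3\delta\}| .
$$
Since $\nu(\partial U_i)=0$, we also have $\area(u_k,U_i)\to\nu(U_i)$ and $\int_{U_i}M(\nabla u_k)\to m(U_i)$ as $k\to\infty$. Choose $k_i>k_{i-1}$ so large that the preceding estimates hold and these two limits are attained up to $1/i$. Then \eqref{eq:old} holds.

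Let $z_i$ be given by Proposition \ref{prop:gluing}. It equals the Lipschitz map $v$ on $\{d\le\delta_i\}$, so \eqref{eq:G} and \eqref{eq:gluing} yield
$$
\area(z_i,U_i\setminus K)\le C\,|\{0<d<3\delta_i\}|\to0 .
$$
As $\nabla z_i=\nabla u$ a.e.\ on $K$, this proves \eqref{eq:new}. Finally, the compactly supported maps $z_i-u_{k_i}$ have gradients bounded in $L^1$, so they are bounded in $L^{n/(n-1)}$. Hence their $L^1$ norms on $U_i\setminus K$ tend to zero. On $K$ they equal $u-u_{k_i}$, which tends to zero in $L^1(K)$.
\end{proof}

\begin{Proposition}[\textbf{Absence of diffuse defect}]\label{prop:diffuse}
We have $m=M(\nabla u)\Leb$ on $F$. Suppose in addition that $(u_k)$ is locally minimizing, or that it is a recovery sequence for $u$. Then:
\begin{itemize}
\item[{\rm(a)}] $\nu=|M(\nabla u)|\Leb$ on $F$;
\item[{\rm(b)}] $M(\nabla u_k)\to M(\nabla u)$ in $L^1(K)$ for every compact $K\subseteq F$ such that $\nabla u|_K$ is continuous.
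\end{itemize}
\end{Proposition}

\begin{proof}
By \eqref{eq:null}, \eqref{eq:old} and \eqref{eq:new}, we have $m(K)=\int_KM(\nabla u)\,dx$ for every compact $K\subseteq F_h$. Inner regularity gives the first assertion. In particular $\nu\ge|M(\nabla u)|\Leb$.

For the same sets $K$,
$$
\area(u_{k_i},U_i)-\area(z_i,U_i)\to\nu(K)-\area(u,K).
$$
If $(u_k)$ is locally minimizing, this limit is nonpositive by definition. If $(u_k)$ is a recovery sequence, it is nonpositive because $z_i\to u$ in $L^1(\Om)$, whence $\liminf_i\area(z_i,\Om)\ge\rilarea(u,\Om)=\lim_i\area(u_{k_i},\Om)$. This proves (a).

Let $K$ be as in (b). Extend $\hM(\nabla u)|_K$ to a continuous map $\omega$ on $\Om$ with $|\omega|\le1$. The nonnegative measures $(|M(\nabla u_k)|-\omega\cdot M(\nabla u_k))\Leb$ converge weakly to $\nu-\omega\cdot m$, which vanishes on $K$. Since $K$ is compact, it follows that $\int_KE_{\nabla u(x)}(\nabla u_k(x))\,dx\to0$. Now apply Lemma \ref{lem:E}(b) and let $t\to0$.
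\end{proof}

\section{Decay of the excess}\label{sec:decay}

For a triple $(u,\nu,m)$, a matrix $A$ and a ball $B_r(x)\subseteq\Om$ we define
$$
\mu_A:=\nu-\hM(A)\cdot m,\qquad\Exc(x,r,A):=r^{-n}\mu_A(B_r(x)).
$$
The measure $\mu_A$ is the weak limit of $E_A(\nabla u_k)\Leb$, so it is nonnegative. It accounts also for the area which cancels, or escapes to infinity in the target, as $k\to\infty$.

\begin{lemma}[\textbf{One step of decay}]\label{lem:decay}
For every $L>0$ there is $C_1=C_1(n,N,L)$ with the following property. For every $\tau\in(0,\frac18)$ there is $\eps_*=\eps_*(n,N,L,\tau)>0$ such that, if the triple is minimal, $|A|\le L$ and $\Exc(x,r,A)\le\eps_*$, then some matrix $A'$ satisfies
\begin{equation}\label{eq:decay}
|A'-A|\le C_1\Exc(x,r,A)^{1/2},\qquad\Exc(x,\tau r,A')\le C_1\tau^2\,\Exc(x,r,A).
\end{equation}
\end{lemma}

\begin{proof}
Here constants $C$ depend only on $n,N,L$, and $C_1$ is chosen at the end. By scaling we take $x=0$ and $r=1$. If the excess vanishes, $A'=A$ works.

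Suppose that the claim fails for some $\tau$. Then there are minimal triples on $B_1$, with excess measures $\mu^j_A$, and matrices $|A_j|\le L$, such that $0<\eps_j^2:=\mu^j_{A_j}(B_1)\to0$ and no $A'$ satisfies \eqref{eq:decay}. We may assume $\eps_j<1$ and $A_j\to A_\infty$. Put $q:=q_{A_\infty}$ and $B:=B_{7/8}$. Going far enough along the $j$-th locally minimizing sequence, we find $f_j\in\Liploc(B_1;\R^N)$ with
\begin{gather}
\int_BE_{A_j}(\nabla f_j)\le2\eps_j^2,\qquad\defect(f_j,B)\le\eps_j^2/j,\label{eq:fj}\\
\mu^j_{A'}(B_\tau)\le\int_{B_{2\tau}}E_{A'}(\nabla f_j)+\eps_j^2/j\qquad\forall A'\in\R^{N\times n}.\label{eq:fj2}
\end{gather}
For \eqref{eq:fj2} we test the weak convergence with a cut-off function between $B_\tau$ and $B_{2\tau}$. The convergence is uniform in $A'$, because $A'$ enters \eqref{eq:E} only through the unit vector $\hM(A')$.

\textit{Step 1: compactness.} Write $f_j(x)=c_j+A_jx+w_j(x)$, where $w_j$ has mean zero on $B$, and let $v_j:=w_j/\eps_j$. By Lemma \ref{lem:E}(a),
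\begin{equation}\label{eq:Gw}
\int_BG(\nabla w_j)\le C\eps_j^2 .
\end{equation}
Set $Y_j:=\{x\in B:|\nabla w_j|>\eps_j^{1/2}\}$ and $p_j:=\chi_{B\setminus Y_j}\nabla v_j$. From \eqref{eq:Gw} and \eqref{eq:Phi},
$$
|Y_j|\le C\eps_j,\qquad\int_{Y_j}|\nabla v_j|\le C\eps_j^{1/2},\qquad\int_B|p_j|^2\le C .
$$
Passing to a subsequence, we obtain $v\in W^{1,2}(B;\R^N)$ with $\|\nabla v\|_{L^2}\le C$, and a finite measure $\lambda$ on $B$, such that
$$
v_j\to v\ \text{ in }L^1(B),\qquad p_j\rightharpoonup\nabla v\ \text{ in }L^2(B),\qquad\eps_j^{-2}G(\nabla w_j)\Leb\rightharpoonup\lambda .
$$
We claim that
\begin{equation}\label{eq:height}
\eps_j^{-2}\int_{B_{3/4}}\Phi(|w_j-\eps_jv|)\to0 .
\end{equation}
Let $\varrho_s$ be a standard mollifier supported in $B_s$, with $s<\frac18$. By Jensen's inequality and \eqref{eq:Phi},
$$
\int_{B_{3/4}}\Phi(|w_j-w_j*\varrho_s|)\le\int_B\Phi(s|\nabla w_j|)\le Cs\,\eps_j^2 .
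$$
So the quantity in \eqref{eq:height} is at most $Cs+\int_{B_{3/4}}|v_j*\varrho_s-v|^2$. Since $v_j*\varrho_s\to v*\varrho_s$ uniformly on $B_{3/4}$, the claim follows on letting $j\to\infty$ and then $s\to0$.

\textit{Step 2: comparison.} We show that, if $h\in W^{1,2}(B;\R^N)$ and $h=v$ a.e.\ outside $B_{1/2}$, then
\begin{equation}\label{eq:comparison}
\limsup_{j\to\infty}\ \eps_j^{-2}\int_{B_{1/2}}E_{A_j}(\nabla f_j)\le\int_{B_{1/2}}q(\nabla h).
\end{equation}
Fix $\delta\in(0,\frac18)$ and a Lipschitz map $\phi:\R^n\to\R^N$. We use Proposition \ref{prop:gluing} with $K=\overline B_{1/2}$, inner map $\eps_j\phi$ and outer map $w_j$. Thus $S=\{\frac12+\delta<|x|<\frac12+2\delta\}$. By \eqref{eq:Phi}, \eqref{eq:G} and \eqref{eq:height}, the corresponding functions $g_j$ satisfy
$$
\limsup_{j\to\infty}\ \eps_j^{-2}\int_Sg_j\le R:=C\int_S|\nabla\phi|^2+\lambda(\overline S)+\delta^{-2}\int_S|v-\phi|^2 .
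$$
In particular $\int_Sg_j\to0$, so \eqref{eq:hyp} holds with $\Lambda=1$ for large $j$. Let $z_j$ be the glued map. Then $c_j+A_jx+z_j$ agrees with $f_j$ outside $U:=B_{1/2+2\delta}\Subset B$. By \eqref{eq:null} and \eqref{eq:fj},
$$
\int_UE_{A_j}(\nabla f_j)\le\int_UE_{A_j}(A_j+\nabla z_j)+\eps_j^2/j .
$$
We estimate the right-hand side by Lemma \ref{lem:E}(d) on $B_{1/2+\delta}$, and by Lemma \ref{lem:E}(a) and \eqref{eq:gluing} on $S$. It follows that the left-hand side of \eqref{eq:comparison} is at most
$$
\int_{B_{1/2+\delta}}q(\nabla\phi)+CR,
$$
with $C$ independent of $\delta$ and $\phi$. Letting $\phi\to h$ in $W^{1,2}(B)$ removes the last term of $R$. Then we let $\delta\to0$. Since $\lambda(\overline S)\le\lambda(\{\frac12<|x|\le\frac12+2\delta\})\to0$, we obtain \eqref{eq:comparison}.

\textit{Step 3: strong convergence and conclusion.} By Lemma \ref{lem:E}(d) and the definition of $Y_j$,
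$$
\eps_j^{-2}\int_{B_{1/2}}E_{A_j}(\nabla f_j)=\int_{B_{1/2}}q(p_j)+\eps_j^{-2}\int_{B_{1/2}\cap Y_j}E_{A_j}(\nabla f_j)+o(1).
$$
The form $q$ is positive definite. Weak lower semicontinuity and \eqref{eq:comparison} show that $v$ minimizes $\int_{B_{1/2}}q(\nabla\,\cdot)$ for its own boundary values. Taking $h=v$, they also show that
\begin{equation}\label{eq:strongblowup}
p_j\to\nabla v\ \text{ in }L^2(B_{1/2}),\qquad\eps_j^{-2}\int_{B_{1/2}\cap Y_j}E_{A_j}(\nabla f_j)\to0 .
\end{equation}
The map $v$ solves a strongly elliptic system with constant coefficients in $B_{1/2}$. Hence $|\nabla v|+|\nabla^2v|\le C$ in $B_{1/4}$.

Set $A_j':=A_j+\eps_j\nabla v(0)$, so that $|A_j'-A_j|\le C\eps_j$. For large $j$, Lemma \ref{lem:E}(a),(c), applied with $L+1$, and \eqref{eq:G} give
$$
E_{A_j'}(\nabla f_j)\le\begin{cases}C\eps_j^2\,|p_j-\nabla v(0)|^2&\text{on }B\setminus Y_j,\\[2pt] CE_{A_j}(\nabla f_j)+C\eps_j^2&\text{on }Y_j.\end{cases}
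$$
From \eqref{eq:fj2}, \eqref{eq:strongblowup} and $|Y_j|\to0$ we conclude that
$$
\limsup_{j\to\infty}\ \eps_j^{-2}\tau^{-n}\mu^j_{A_j'}(B_\tau)\le C\tau^{-n}\int_{B_{2\tau}}|\nabla v-\nabla v(0)|^2\le C\tau^2 .
$$
The constants do not depend on $\tau$. If $C_1$ is larger than all of them, then $A_j'$ satisfies \eqref{eq:decay} for large $j$, a contradiction.
\end{proof}

\begin{Definition}[\textbf{Singular set}]
A point of $\Om$ is regular for the triple $(u,\nu,m)$ if it has a neighbourhood in which $u$ is a real analytic solution of \eqref{eq:MSS} and $\nu=|M(\nabla u)|\Leb$. The relatively closed set of the remaining points is denoted by $\Sigma$.
\end{Definition}

\begin{Proposition}[\textbf{$\eps$-regularity}]\label{prop:epsreg}
For every $L>0$ there is $\eps_0=\eps_0(n,N,L)>0$ with the following property. If the triple is minimal, $B_r(x)\subseteq\Om$, $|A|\le L$ and $\Exc(x,r,A)\le\eps_0$, then $B_{r/2}(x)\cap\Sigma=\emptyset$ and $|\nabla u|\le L+1$ in $B_{r/2}(x)$.
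\end{Proposition}

\begin{proof}
Let $x=0$ and $r=1$. Constants may depend on $L$. Apply Lemma \ref{lem:decay} with $L+1$, fix $\tau\in(0,\frac18)$ with $C_1\tau\le1$, and choose $\eps_0$ so that
$$
2^n\eps_0\le\eps_*,\qquad C_1(2^n\eps_0)^{1/2}\le1-\tau^{1/2}.
$$
Let $y\in B_{1/2}$, $r_i:=\tau^i/2$ and $A_0:=A$. Then $\Exc(y,r_0,A_0)\le2^n\eps_0$. By induction, Lemma \ref{lem:decay} gives matrices $A_i$ with
$$
\Exc(y,r_i,A_i)\le2^n\eps_0\tau^i,\qquad|A_{i+1}-A_i|\le(1-\tau^{1/2})\tau^{i/2},\qquad|A_i|\le L+1 .
$$
They converge to a matrix $A(y)$, and $|A_i-A(y)|\le\tau^{i/2}$.

Passing to the limit in Lemma \ref{lem:E}(b) along $(u_k)$, we get the inequalities between measures
$$
|Du-A_i\Leb|\le C(t\Leb+t^{-1}\mu_{A_i}),\qquad\nu\le C(\Leb+\mu_{A_i}).
$$
Given $s\in(0,\frac12]$, choose $i$ with $r_{i+1}<s\le r_i$ and take $t=\tau^{i/2}$. This gives
\begin{equation}\label{eq:campanato}
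|Du-A(y)\Leb|(B_s(y))\le Cs^{n+1/2},\qquad\nu(B_s(y))\le Cs^n .
\end{equation}
By the second estimate, $B_{1/2}\subseteq F$ and $u$ is Lipschitz in $B_{1/2}$. By the first, $\nabla u(y)=A(y)$ for a.e.\ $y\in B_{1/2}$. If $y,y'\in B_{1/2}$ and $s:=|y-y'|\le\frac14$, the first estimate on $B_s(y)\subset B_{2s}(y')$ gives $|A(y)-A(y')|\le Cs^{1/2}$. Thus $u\in C^{1,1/2}(B_{1/2};\R^N)$ and $|\nabla u|\le L+1$.

By Proposition \ref{prop:diffuse}, $\nu=|M(\nabla u)|\Leb$ in $B_{1/2}$ and $M(\nabla u_k)\to M(\nabla u)$ in $L^1_{\rm loc}(B_{1/2})$. Let $U\Subset B_{1/2}$ be open and $\varphi\in C^1_c(U;\R^N)$. By \eqref{eq:shear},
$$
M(\nabla u_k+\nabla\varphi)=T_{\nabla\varphi}M(\nabla u_k)\to M(\nabla u+\nabla\varphi)\qquad\text{in }L^1(U).
$$
Since $\defect(u_k,U)\to0$, we obtain $\area(u,U)\le\area(u+\varphi,U)$. Hence $u$ is a weak solution of \eqref{eq:MSS} in $B_{1/2}$.

The integrand $|M(\cdot)|$ is real analytic. As $M$ is affine along rank-one lines, the Hessian of $|M(\cdot)|$ at any matrix $A$ agrees with $2q_A$ on rank-one matrices, so the strict Legendre--Hadamard condition holds. By Morrey's theorem \cite[Chapter 6]{Mo}, $C^1$ weak extremals of such integrands are real analytic.
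\end{proof}

\section{Proof of Theorem \ref{teo:main}}\label{sec:main}

We first prove a local statement which contains both cases of Theorem \ref{teo:main}.

\begin{theorem}\label{teo:triples}
Let $(u_k)$ be a locally minimizing sequence converging to $(u,\nu,m)$. Then
\begin{equation}\label{eq:aeexcess}
\lim_{r\to0^+}\Exc(x,r,\nabla u(x))=0\qquad\text{for a.e. }x\in\Om .
\end{equation}
Consequently $|\Sigma|=0$, and \eqref{eq:strong} holds.
\end{theorem}

\begin{proof}
Since $|\Om\setminus F|=0$, Proposition \ref{prop:diffuse} identifies the absolutely continuous parts of $\nu$ and $m$. Hence, for a.e.\ $x$,
$$
\frac{\nu(B_r(x))}{|B_r|}\to|M(\nabla u(x))|,\qquad\frac{m(B_r(x))}{|B_r|}\to M(\nabla u(x))\qquad\text{as }r\to0^+ .
$$
This gives \eqref{eq:aeexcess}, and each such $x$ is regular by Proposition \ref{prop:epsreg}. Every compact subset of $\Om\setminus\Sigma$ is contained in $F$, and $\nabla u$ is continuous on it. So \eqref{eq:strong} follows from Proposition \ref{prop:diffuse}(b).
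\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
In both cases the areas are bounded, so a subsequence converges to a triple. By Theorem \ref{teo:triples} it suffices to show that $(u_k)$ is locally minimizing.

In case (D), compactly supported perturbations of $u_k$ are admissible in \eqref{eq:plateau}. So $\defect(u_k,U)$ is at most the difference between $\area(u_k,\Om)$ and the infimum, and this tends to zero.

In case (R), suppose the contrary. Then there are $U\Subset\Om$, $\eta>0$ and, along a subsequence, maps $z_k\in\Liploc(\Om;\R^N)$ with
$$
\spt(z_k-u_k)\subset U,\qquad\area(z_k,\Om)\le\area(u_k,\Om)-\eta .
$$
The maps $z_k-u_k$ are bounded in $W^{1,1}_0(U;\R^N)$. Hence a further subsequence of $(z_k)$ converges in $L^1(\Om;\R^N)$ to a map $z$ which equals $u$ outside $U$. Then $\rilarea(z,\Om)\le\rilarea(u,\Om)-\eta$, which contradicts the minimality of $u$.
\end{proof}

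\begin{Remark}\rm
If $u$ minimizes $\rilarea(\cdot,\Om)$ only with respect to perturbations compactly supported in an open set $\Om'\subset\Om$, the same proof gives the conclusion in $\Om'$. This covers the relaxed Dirichlet problem in which $u$ is prescribed on $\Om\setminus\Om'$.
\end{Remark}

Compactness makes the result uniform.

\begin{theorem}[\textbf{Singular points of bounded density}]\label{teo:porous}
For every $\Lambda>0$ there are $\kappa\in(0,1)$ and $\beta>0$, depending only on $n,N,\Lambda$, such that every minimal triple has the following properties.
\begin{itemize}
\item[{\rm(i)}] If $B_r(x)\subseteq\Om$ and $\nu(B_r(x))\le\Lambda r^n$, then $B_r(x)\setminus\Sigma$ contains a ball of radius $\kappa r$ on which $|\nabla u|\le1/\kappa$.
\item[{\rm(ii)}] The set $\{x\in\Sigma:\limsup_{r\to0^+}r^{-n}\nu(B_r(x))<\Lambda\}$ has Hausdorff dimension at most $n-\beta$.
\end{itemize}
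\end{theorem}

\begin{proof}
(i) Suppose that no $\kappa$ works. After rescaling, there are minimal triples $(u^j,\nu^j,m^j)$ on $B_1$, with $\nu^j(B_1)\le\Lambda$, for which the assertion fails with $\kappa=1/j$. Subtracting constants and passing to a subsequence, we have $u^j\to u$ in $L^1(B_1)$, $\nu^j\rightharpoonup\nu$ and $m^j\rightharpoonup m$.

The limit triple is minimal. Indeed, fix a countable family of test functions which is dense in $C_c(B_s)$ for each rational $s<1$. Choose $f_j$ so far along the $j$-th sequence that
$$
\defect(f_j,B_{1-1/j})+\|f_j-u^j\|_{L^1(B_{1-1/j})}\le1/j,\qquad\area(f_j,B_{1-1/j})\le\Lambda+1,
$$
and that $|M(\nabla f_j)|\Leb$ and $M(\nabla f_j)\Leb$ differ from $\nu^j$ and $m^j$ by at most $1/j$ on the first $j$ test functions. Then $(f_j)$ is locally minimizing and converges to $(u,\nu,m)$.

By \eqref{eq:aeexcess} there are a ball $B_s(y)\Subset B_1$ and a matrix $A$ with $s^{-n}\mu_A(\overline B_s(y))<\eps_0(n,N,|A|+1)$. Since $\mu_A^j\rightharpoonup\mu_A$, the same inequality holds for $\mu^j_A$ when $j$ is large. By Proposition \ref{prop:epsreg}, the ball $B_{s/2}(y)$ is regular for the $j$-th triple, and $|\nabla u^j|\le|A|+2$ there. This is a contradiction for large $j$.

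(ii) The set in question is contained in the union, over the integers $h\ge1$, of
$$
Z_h:=\{x\in\Sigma:B_{1/h}(x)\subseteq\Om,\ \nu(B_r(x))\le\Lambda r^n\ \ \forall r<1/h\}.
$$
Fix an integer $p>4\sqrt n/\kappa$, and divide a cube $Q$ of side $\ell<1/h$ into $p^n$ equal cubes. One of them misses $Z_h$. Indeed, if a small cube containing the centre of $Q$ contains a point $x\in Z_h$, then $B_{\ell/4}(x)\subset Q$. By (i), this ball contains a ball of radius $\kappa\ell/4$ disjoint from $\Sigma$, which in turn contains a small cube. Iterating, we cover $Z_h\cap Q$ by $(p^n-1)^i$ cubes of side $p^{-i}\ell$. So $Z_h$ has dimension at most $\log(p^n-1)/\log p=:n-\beta$.
\end{proof}

\section{The absolutely continuous part of the envelope of $\rilarea$}\label{sec:envelope}

The set function $\rilarea(u,\cdot)$ is increasing, and superadditive on disjoint open sets. Therefore $\rilrilarea(u,\cdot)$ is a metric outer measure, hence a measure on Borel sets. It is finite when $\rilarea(u,\Om)<\infty$.

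\begin{proof}[Proof of Theorem \ref{teo:envelope}]
(i) Every subsequence of a recovery sequence has a further subsequence converging to a triple. By Lusin's theorem there are compact sets $K\subseteq F$, with $|\Om\setminus K|$ arbitrarily small, such that $\nabla u|_K$ is continuous. By Proposition \ref{prop:diffuse}(b), $\nabla u_k\to\nabla u$ in measure along the further subsequence. Hence the whole sequence converges in measure.

(ii) Let $U\subseteq\Om$ be open, and take a recovery sequence on $U$ converging to a triple. By Proposition \ref{prop:diffuse}, $\nu\ge|m|\ge|M(\nabla u)|\Leb+|D^su|$. This yields the inequality of \cite{ADM},
\begin{equation}\label{eq:ADM}
\rilarea(u,U)\ge\area(u,U)+|D^su|(U).
\end{equation}
Summing over open coverings, we get $\rilrilarea(u,\cdot)\ge|M(\nabla u)|\Leb+|D^su|$.

Now take a recovery sequence on $\Om$ converging to a triple $(u,\nu,m)$. For $B_r(x)\Subset\Om$,
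$$
\rilrilarea(u,B_r(x))\le\rilarea(u,B_r(x))\le\nu(\overline B_r(x)).
$$
By Proposition \ref{prop:diffuse}(a), the density of $\rilrilarea(u,\cdot)$ with respect to $\Leb$ is therefore at most $|M(\nabla u)|$ almost everywhere. This proves (ii).

(iii) Let $u_k\to u$ in $L^1(\Om;\R^N)$ be $C^1$ maps with equi-integrable minors. Along a subsequence they converge to a triple with $\nu\ll\Leb$ and $\area(u_k,\Om)\to\nu(\Om)$. Lemma \ref{lem:replacement} with $K=F_h$ gives
$$
\rilarea(u,\Om)\le\lim_{i\to\infty}\area(z_i,\Om)=\area(u,F_h)+\nu(\Om\setminus F_h).
$$
Letting $h\to\infty$ and using \eqref{eq:ADM}, we obtain $\rilarea(u,\Om)=\area(u,\Om)$.

Conversely, suppose that this equality holds, and let $(u_k)$ be any recovery sequence. By (i), $M(\nabla u_k)\to M(\nabla u)$ in measure, and by assumption the $L^1$ norms converge. Hence the minors converge in $L^1(\Om)$, and in particular they are equi-integrable.
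\end{proof}

\section{Appendix}

The following inequality was used in Lemma \ref{lem:cell}. It is a consequence of the isoperimetric inequality of Federer and Fleming \cite{FF} and of White's theorem on least-area mappings \cite{Wh}. We include a direct proof by the projection method of \cite{FF}.

\begin{lemma}[\textbf{Isoperimetric inequality for maps}]\label{lem:iso}
Let $3\le j\le n$, let $\sigma=[-1,1]^j$, and let $f:\partial\sigma\to\R^N$ be Lipschitz with $\int_{\partial\sigma}|M_{j-1}(\nabla f)|\le V$, where $V>0$. Then $f$ has a Lipschitz extension $W:\sigma\to\R^N$ with $\int_\sigma|M_j(\nabla W)|\le CV^{j/(j-1)}$.
\end{lemma}

\begin{proof}
If $N<j$ any Lipschitz extension works, so let $N\ge j$. For a Lipschitz map $h$ on a domain of dimension $i$, write $\vol(h):=\int|M_i(\nabla h)|$. This quantity is invariant under bi-Lipschitz changes of variables. Let $\mathcal K_d$ be the $d$-dimensional skeleton of a cubical grid in $\R^N$, whose side $\ell$ will be chosen below.

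Let $d\ge j-1$ and let $h:\partial\sigma\to\mathcal K_d$ be Lipschitz. Suppose that a point $p_Q\notin h(\partial\sigma)$ has been chosen in the relative interior $Q^\circ$ of each $d$-cell $Q$. Let $P$ be, on each $Q$, the radial projection from $p_Q$ onto $\partial Q$. Then
$$
H(x,t):=(1-t)h(x)+tP(h(x)),\qquad(x,t)\in\partial\sigma\times[0,1],
$$
is a Lipschitz homotopy in $\mathcal K_d$ from $h$ to a map into $\mathcal K_{d-1}$. It satisfies $|\partial_tH|\le C\ell$, and it is stationary on $h^{-1}(\mathcal K_{d-1})$.

Suppose first that $d\ge j$. Then $h(\partial\sigma)$ is $\Ha^d$-negligible, so almost every point of the cube $Q'$, concentric with $Q$ and of half the side, is an admissible $p_Q$. For such a point, the local Lipschitz constant of $(1-t){\rm id}+tP$ at $y\in Q^\circ$ is at most $C\ell/|y-p_Q|$. Hence
$$
|M_{j-1}(\nabla_xH(\cdot,t))|\le C\Big(\frac\ell{|h-p_Q|}\Big)^{j-1}|M_{j-1}(\nabla h)|\qquad\text{a.e. on }h^{-1}(Q^\circ).
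$$
Since $j-1<d$, the mean of $(\ell/|y-p|)^{j-1}$ over $p\in Q'$ is at most $C$, uniformly in $y\in Q$. We can thus choose each $p_Q$ so that the integral of the right-hand side over $h^{-1}(Q^\circ)$ is at most $C\int_{h^{-1}(Q^\circ)}|M_{j-1}(\nabla h)|$. Summing over $Q$, we get
$$
\vol(P\circ h)\le C\,\vol(h),\qquad\vol(H)\le C\ell\,\vol(h).
$$

Starting from $f$, we apply this for $d=N,\dots,j$. We obtain a homotopy of volume at most $C\ell V$ from $f$ to a map $h$ into $\mathcal K_{j-1}$ with $\vol(h)\le C_0V$, where $C_0$ does not depend on $\ell$. Choose $\ell$ so that $\ell^{j-1}=2C_0V$. By the area formula $\Ha^{j-1}(h(\partial\sigma))<\ell^{j-1}$, so $h$ omits an interior point of every $(j-1)$-cell. One more projection deforms $h$, within $\mathcal K_{j-1}$, to a map into $\mathcal K_{j-2}$, which we then contract linearly to a point. The images of these last two homotopies are $\Ha^j$-negligible, so they have volume zero.

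Finally, we place the successive homotopies on concentric shells of $\sigma$, and extend by a constant on the central cube. The resulting map $W$ satisfies $\vol(W)\le C\ell V\le CV^{j/(j-1)}$.
\end{proof}

\end{document}
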